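\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{mainthm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title[Sums of Kloosterman sums on generic deformations]{Sums of Kloosterman sums on generic deformations of $\G_0(N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\eps>0$ and let $N$ be large in terms of $\eps$. For almost every Fuchsian group in a neighbourhood of $\G_0(N)$ in Teichm\"uller space, we show that $\sum_{c\le x}S(m,n;c)/c$ equals the contribution of the exceptional eigenvalues plus $O((|mn|x)^\eps)$, for all $m,n\ne0$ and all $x$. This is the error term conjectured by Linnik and Selberg, in its uniform form. The same estimate holds for Kloosterman sums formed with a modular symbol, and both Kloosterman zeta functions satisfy a bound of Lindel\"of type. We also give open families of groups in which the exceptional terms are negligible.
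\end{abstract}

\subjclass[2020]{Primary 11L05; Secondary 11F67, 11F72, 30F60.}
\keywords{Kloosterman sum, Linnik--Selberg conjecture, modular symbol, Teichm\"uller space, exceptional eigenvalue.}
\maketitle

\section{Introduction}

Let $\G$ be a cofinite Fuchsian group with a cusp of width one at $\infty$. With $e(y)=e^{2\pi iy}$, its Kloosterman sums are
$$S(m,n;c)=\sum_{\substack{\g\in\G_\infty\backslash\G/\G_\infty\\ c_\g=c}}e\Big(\frac{na_\g+md_\g}{c}\Big),\qquad \g=\begin{pmatrix}a_\g&b_\g\\c_\g&d_\g\end{pmatrix}.$$
The conjecture of Linnik \cite{L} and Selberg \cite{S} for the modular group, in the form given by Sarnak and Tsimerman \cite{ST}, is
\begin{equation}\label{LS}
\sum_{c\le x}\frac{S(m,n;c)}{c}\ll(|mn|x)^\eps .
\end{equation}
For fixed $m,n$, Kuznetsov \cite{K} obtained $x^{1/6}(\log x)^{1/3}$. Sono \cite{So} recently improved the logarithm, but the exponent $1/6$ still stands. Assuming the Ramanujan conjecture, the uniform bound of \cite{ST} is $(x^{1/6}+(mn)^{1/6})(mnx)^\eps$. These results rest on Weil's bound. For a general $\G$ one has only the error term $O_{m,n}(x^{1/3})$ of Good \cite{Go}, after the terms coming from exceptional eigenvalues are removed.

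Diamantis, Friedberg and Str\"omberg \cite{DFS} recently studied the sums $S^*(m,n;c)$ in which each $\g$ is weighted by the modular symbol $\langle f,\g\rangle=-2\pi i\int_{i\infty}^{\g i\infty}f(z)\,dz$ of a cusp form $f$ of weight two. For $\G_0(N)$ they continue
$$Z^*_{m,n}(s)=\sum_c\frac{S^*(m,n;c)}{c^{2s}}$$
to $\Re s>1/2$, with growth $|\Im s|^{7/2+\eps}$. Assuming that $S^*$ has growth exponent $\beta\in(0,1)$, they deduce the error term $x^{7\beta/9+\eps}$ for $\sum_{c\le x}S^*(m,n;c)/c$. They conjecture that this sum is $O_{m,n}(x^\eps)$, and their computations suggest a Lindel\"of hypothesis for $Z^*_{m,n}$.

In this article we obtain bounds of the conjectured shape, for both $S$ and $S^*$, when the group is a generic deformation of $\G_0(N)$. Let $G$ have finite index in $PSL_2(\Z)$, and let $E$ be the set of $G$-orbits of edges of the Farey tessellation. Penner's coordinates attach a Fuchsian group $G_\tau\cong G$ to each $\tau\in\Omega=[-1,1]^E$ (Section~\ref{groups}). These groups fill a neighbourhood of $G$ in its Teichm\"uller space. We call $G$ \emph{$r$-tangle-free} if, for every Farey triangle, the elements of $G$ moving it a distance at most $r$ in the dual tree generate a cyclic group. For each $r$ this holds for $\G_0(N)$ when $N$ is large (Lemma~\ref{tangle}).

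We now state the main results. Fix $0<\eps<1$, and let $G$ be $r$-tangle-free with $r$ sufficiently large in terms of $\eps$. \emph{Then Theorems~\ref{A} and \ref{B} hold for $\G=G_\tau$ and every cusp form $f$ of weight two on $\G$, for all $\tau\in\Omega$ outside a set of Hausdorff codimension at least $1/\eps$.} Let $s_1,\dots,s_M\in(1/2,1)$ be the numbers for which $s_j(1-s_j)$ is an eigenvalue of the Laplacian on $\G\backslash\mathbb H$. Put $\mu=\sqrt{|mn|}$. The implied constants depend on $\G$, $f$ and $\eps$ only.

\begin{mainthm}\label{A} Suppose that $m,n\ne0$.
\begin{enumerate}
\item The function $Z^*_{m,n}(s)$ is holomorphic in $\Re s>1/2$, apart from poles of order at most two at the $s_j$.
\item For $\sigma\ge1/2+\eps$ and $|t|\ge1$ we have $Z^*_{m,n}(\sigma+it)\ll|mnt|^\eps$.
\end{enumerate}
The same holds for $Z_{m,n}(s)=\sum_cS(m,n;c)c^{-2s}$, whose poles are simple.
\end{mainthm}

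\begin{mainthm}\label{B} Suppose that $m,n\ne0$. There are numbers $q_j,r_j\ll|mn|^\eps$ such that, for all $x\ge1$,
$$\sum_{c\le x}\frac{S^*(m,n;c)}{c}=\sum_{j=1}^M\Big(\frac x\mu\Big)^{2s_j-1}\Big(q_j\log\frac x\mu+r_j\Big)+O\big((|mn|x)^\eps\big).$$
The same holds for $S(m,n;c)$, with $q_j=0$.
\end{mainthm}

Theorem~\ref{B} includes the whole Selberg range $x<\sqrt{|mn|}$. Combining it with a theorem of Hide and Magee \cite{HM}, we obtain groups for which \eqref{LS} itself holds.

\begin{mainthm}\label{C} For every $\eps>0$ there is a group $G$ of positive genus such that, for almost every $\tau$ in a neighbourhood of $0$, both $S$ and $S^*$ satisfy \eqref{LS} on $G_\tau$, for all $m,n\neq0$ and $x\ge1$.
\end{mainthm}

These results have two limitations. They say nothing about the point $\tau=0$, so \eqref{LS} and the conjecture of \cite{DFS} remain open for $\G_0(N)$ itself. Also, the group has to change as $\eps$ tends to zero.

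The proofs use high moments in $\tau$ of the smoothed sums. As $\tau$ varies, each cusp of $G_\tau$ moves along the real line, with a velocity in $\R^E$. The main new ingredient is Lemma~\ref{key}: on a tangle-free surface, approximate linear relations among these velocities are hardly more frequent than the trivial ones, down to arbitrarily small scales. This gives square-root cancellation when $x\le\mu$, and also when the sum is twisted by $c^{it}$ with $t$ large. The remaining case is reduced to the first by the method of Goldfeld and Sarnak \cite{GS}.

Chatzakos and Dimakis \cite{CD} and Voskou \cite{V} recently proved square-root cancellation in hyperbolic counting problems for almost every base point. A Kloosterman sum has no base point, and we vary the group instead. Several of our tools are borrowed. Tangles were introduced for graphs by Friedman \cite{Fr} and for surfaces by Monk and Thomas \cite{MT}. The vector fields in Lemma~\ref{velocity} are familiar from the theory of shear coordinates \cite{Sa,SWW}. Lemma~\ref{IB} is a form of the Ihara--Bass identity, used in the manner of \cite{BBK,BC}. The inductions on scales follow the pattern of Bourgain--Guth \cite{BG} and Bourgain--Demeter \cite{BD}. As in Petridis \cite{P} and \cite{DFS}, modular symbols are obtained by differentiating a character.

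Section~\ref{prelim} describes the groups $G_\tau$ and their continued fractions, and Section~\ref{counting} proves the counting lemma. Section~\ref{energy} applies it to the moduli $c_\g$. Section~\ref{moments} establishes the moment estimates. Theorems~\ref{A} and \ref{B} are proved in Section~\ref{zeta}, and Theorem~\ref{C} in Section~\ref{exceptional}.

\section{Preliminaries}\label{prelim}

\subsection{General notation}\label{notation}
For $\G$ as above, the moduli satisfy $c\ge1$, and there are $O(x^2)$ double cosets with $c_\g\le x$ \cite[Chapter 2]{I}. We write $S_\omega(m,n;c)$ for the Kloosterman sum with weights $\omega(\g)$. A homomorphism $\omega:\G\to\R$ is \emph{cuspidal} if it vanishes on parabolic elements. Every modular symbol is a complex linear combination of these. For cuspidal $\omega$ there is a smooth real function $F$ on $\mathbb H$ with $F(\g z)=F(z)+\omega(\g)$ and with $dF$ compactly supported modulo $\G$. It satisfies $F(z)\ll1+|\log\Im z|$, and hence $\omega(\g)\ll\log2c_\g$.

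Fix a smooth $\Theta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $W(y)=\Theta(y)-\Theta(2y)$. Then $\sum_xW(c/x)=1$ for $c\ge1$, where $x$ runs over the \emph{dyadic} numbers $1,2,4,\dots$. On $\R^E$ we use the maximum norm $|\cdot|$.

\subsection{The groups $G_\tau$}\label{groups}
The $\lambda$-length of two horocycles at signed distance $d$ is $e^{d/2}$. We use the following facts from Penner \cite{Pe}. For $\tau\in\R^E$ there is an ideal triangulation of $\mathbb H$ with the combinatorics of the Farey tessellation, and with a horocycle at each vertex, in which the edges in the orbit $\mathfrak e\in E$ have $\lambda$-length $\exp\tau_{\mathfrak e}$. It is unique up to isometry, and $G$ acts on it through a cofinite Fuchsian group $G_\tau$. The map $\tau\mapsto G_\tau$ is a submersion onto Teichm\"uller space. The shear along an edge is the alternating sum of the coordinates of $\tau$ on the four other sides of the two adjacent triangles. If $G$ has torsion, these facts are applied to a torsion-free normal subgroup of finite index.

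We label vertices by $\mathbb P^1(\mathbb Q)$ and write $\lambda(p,q)$ for their $\lambda$-lengths. For a vertex $o$, let $z_o$ be the boundary coordinate that puts $o$ at $\infty$, its horocycle at height one, and a chosen neighbour of $o$ at $0$. Then
\begin{equation}\label{dist}
|z_o(p)-z_o(q)|=\frac{\lambda(p,q)}{\lambda(o,p)\lambda(o,q)}.
\end{equation}
For $\tau\in\Omega$, consecutive neighbours of $o$ are therefore at distance $\asymp1$. Let $h(\tau)$ be the width of the cusp $\infty$ in the coordinate $z_\infty$. We normalize $G_\tau$ by using the coordinate $\zeta=z_\infty/h$. Then
\begin{equation}\label{entries}
c_\g=h\,\lambda(\infty,\g\infty),\qquad a_\g/c_\g=\zeta(\g\infty),\qquad d_\g/c_\g=-\zeta(\g^{-1}\infty).
\end{equation}
The symbols $\nabla$ and $\partial^\alpha$ denote derivatives in $\tau$.

\begin{lem}\label{tangle} For every $r$, the group $\G_0(N)$ is $r$-tangle-free for all large $N$.
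\end{lem}
\begin{proof}
After conjugating in $PSL_2(\Z)$ we may consider one fixed triangle. The elements moving it by at most $r$ then lie in a finite set independent of $N$. Any two of them are simultaneously triangular modulo $N$, so their commutator has trace $2$ modulo $N$. For large $N$ the trace equals $2$. The two elements then have a common fixed point, and by discreteness they commute. An abelian Fuchsian group is cyclic.
\end{proof}

\subsection{Words}
A \emph{word} $\pi=(p_0,\dots,p_k)$, $k\ge1$, with \emph{digits} $a_1,\dots,a_{k-1}\ge1$, is the image under an element of $PGL_2(\Z)$ of the sequence of convergents
$$\infty,\quad 0,\quad [0;a_1],\quad\dots,\quad[0;a_1,\dots,a_{k-1}].$$
We regard the element of $PGL_2(\Z)$ as part of the data. An \emph{extension} of $\pi$ is obtained by appending zero or more digits. Any two distinct vertices are joined by a word, and subwords and reversals of words are words.

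The \emph{fan} at $p_i$ consists of the $a_i$ triangles at $p_i$ between the edges $p_{i-1}p_i$ and $p_ip_{i+1}$. The successive fans form a geodesic path in the dual tree, so each of their triangles has an entry edge and an exit edge. When a word is understood, we write $z=z_{p_0}$, $\lambda_i=\lambda(p_0,p_i)$ and $\lambda(\pi)=\lambda_k$.

\begin{lem}\label{words} For $\tau\in\Omega$ the following hold, with constants independent of $G$.
\begin{enumerate}
\item If $i'<i<i''$, then $\lambda(p_{i'},p_{i''})\asymp a_i\lambda(p_{i'},p_i)\lambda(p_i,p_{i''})$. In particular, $\lambda_{i+1}\asymp a_i\lambda_i$ and $|z(p_{i''})-z(p_i)|\asymp a_i^{-1}\lambda_i^{-2}$.
\item There is $c_0>0$ with $\lambda_k\gg e^{c_0(k-i)}\lambda_i$ for $1\le i\le k$. Also $\sum_i\log2a_i\ll\log(2+\lambda_k)$.
\item For $Y\ge1$, there are $O(Y^2)$ extensions $\pi'$ of $\pi$ with $\lambda(\pi')\le Y\lambda(\pi)$.
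\item $\partial^\alpha\lambda_k\ll_\alpha k^{|\alpha|}\lambda_k$.
\end{enumerate}
\end{lem}
\begin{proof}
Use the coordinate $z_{p_i}$. The vertex $p_{i''}$ lies between $p_{i+1}$ and the next neighbour of $p_i$ beyond it, and similarly for $p_{i'}$ and $p_{i-1}$. Their distance is thus $\asymp a_i$, and (1) follows from \eqref{dist}.

The intervals between $z(p_i)$ and $z(p_{i+1})$ are nested. By (1), each omits a fixed proportion of its predecessor. The last has length $\gg\lambda_k^{-2}$, so $\lambda_k\gg e^{c_0k}$. Together with (1) this gives (2).

In particular $\lambda(p,q)\gg1$ for $p\ne q$. The endpoints in (3) are therefore $\gg(Y\lambda(\pi))^{-2}$ apart, and they lie in an interval of length $O(\lambda(\pi)^{-2})$. Each has at most two continued fractions, which proves (3).

Finally, adding distances in the coordinate $z_{p_i}$ gives
$$\lambda_{i+1}=\lambda(p_i,p_{i+1})\Big(|z_{p_i}(p_{i-1})-z_{p_i}(p_{i+1})|\,\lambda_i+\frac{\lambda_{i-1}}{\lambda(p_{i-1},p_i)}\Big),\qquad\lambda_0=0.$$
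The distance here is a sum of $a_i$ monomials of the form \eqref{dist}. So $\lambda_k$ is a Laurent polynomial in the $\exp\tau_{\mathfrak e}$, of degree $O(k)$ and with positive coefficients. This gives (4).
\end{proof}

For an edge $e$ whose endpoints have finite coordinates $u,v$, put $t_e(y)=(y-u)(v-y)/|v-u|$.

\begin{lem}\label{velocity} Let $q$ be the endpoint of an extension of $\pi=(p_0,\dots,p_k)$. Then
$$\nabla z(q)=Q_\pi(z(q))+\sum_{i\ge k}U_i,\qquad U_i=\sum_e t_e(z(q))\,\mathbf s_e .$$
Here $Q_\pi$ is an $\R^E$-valued polynomial of degree at most two that does not depend on the extension. The edge $e$ runs over the exit edges in the fan at $p_i$, and $\mathbf s_e$ is a signed sum of the basis vectors of the four other sides of the triangles adjacent to $e$. Moreover:
\begin{enumerate}
\item $\sum_{i\ge k}|U_i|\ll\lambda_k^{-2}$;
\item if $i\ge2$ and $e,e'$ are the entry and exit edges of the last triangle of the fan at $p_i$, then $t_e(z(q))-t_{e'}(z(q))\asymp\lambda_{i+1}^{-2}$.
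\end{enumerate}
\end{lem}
\begin{proof}
The point $z(q)$ is determined by the first triangle of the path and the shears along the exit edges. The first triangle has a vertex at $\infty$, so its motion contributes an affine vector field. Changing the shear along $e$ moves the points beyond $e$ by the translation along $e$, whose vector field is $\pm t_e$. This gives the formula, with the fans before $p_k$ included in $Q_\pi$.

For the $a_i$ edges in $U_i$ we have $0\le t_e(z(q))\le|z(q)-z(p_i)|\ll a_i^{-1}\lambda_i^{-2}$. So (1) follows from Lemma~\ref{words}(2). For (2), let $u=z(p_i)$, and let $v,w$ be the other endpoints of $e,e'$. By \eqref{dist},
$$t_e(z(q))-t_{e'}(z(q))=(z(q)-u)^2\frac{|v-w|}{|v-u||w-u|}\asymp(a_i^{-1}\lambda_i^{-2})^2\lambda_i^2\asymp\lambda_{i+1}^{-2}.\qedhere$$
\end{proof}

\subsection{Stopped words}
Until the end of Section~\ref{moments}, $X$ is a large parameter and all words have $\lambda(\pi)\le X^2$. We work on a cube $\cQ\subset\Omega$ of side $\asymp1/\log X$. By Lemma~\ref{words}(4), we may take it so small that every $\lambda$-length which is at most $X^{10}$ somewhere on $\cQ$ varies on $\cQ$ by a factor at most $2$. \emph{Whenever $\lambda$-lengths are used to sort or to weight words, they are evaluated at the centre of $\cQ$.} The estimates above are unaffected by this convention.

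A word is \emph{$L$-stopped} if $\lambda_k\ge L$ and $\lambda_i<L$ for $1\le i<k$. If $\pi$ is $L$-stopped and $Y\ge1$, its $YL$-stopped extensions $\pi'$ satisfy
\begin{equation}\label{weight}
\sum_{\pi'}\frac{\lambda(\pi)}{\lambda(\pi')}\ll Y^2\log X.
\end{equation}
Indeed, if $\pi'\ne\pi$, there are $O(Y^2)$ choices for $\pi'$ without its last digit $a$, and the summand is $O(1/a)$. If $\lambda(\pi')$ is confined to an interval $[Y',YY']$, the factor $\log X$ can be replaced by $\log2Y$.

We shall twice avoid large digits by the following choice of scale.

\begin{lem}\label{pigeon} Let $0<\kappa<1$. Consider a list of $\lceil\kappa^{-2}\rceil$ numbers greater than $1$, each the $\kappa^{-2}$-th power of its predecessor. If $b_i\ge1$ and $\sum\log b_i\le\mathcal L$, then for some $\Lambda$ in the list at most $2\kappa\mathcal L/\log\Lambda$ of the $b_i$ exceed $\Lambda^\kappa$.
\end{lem}
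\begin{proof}
The intervals $(\Lambda^\kappa,\Lambda^{1/\kappa}]$ are disjoint, so the $b_i$ in one of them contribute at most $\kappa^2\mathcal L$ to the sum. There are at most $\kappa\mathcal L/\log\Lambda$ of these, and the same bound holds for the number of $b_i>\Lambda^{1/\kappa}$.
\end{proof}

\section{Linear relations among the velocities of the cusps}\label{counting}

Let $\tau\in\cQ$, $2\le M\le X$ and $H\ge1$. Let $V\subset\R^E$ be a subspace of dimension at most $\nu$. For $1\le b\le\nu$, let $\pi_b$ be an $L_b$-stopped word. We call a tuple $(\pi_b')$ of $ML_b$-stopped extensions \emph{resonant} if there are endpoints $q_b$ of extensions of $\pi_b'$, and real $c_b$ with $L_b^2\le|c_b|\le2L_b^2$, such that
$$\dist\Big(\sum_bc_b\nabla z(q_b),\,V\Big)\le HM^{-2}.$$
Each $z(q_b)$ is the coordinate based at the first vertex of $\pi_b$.

\begin{lem}\label{key} If $G$ is $r$-tangle-free with $r$ large enough in terms of $\nu$, then
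$$\sum_{(\pi'_b)\ \mathrm{resonant}}\ \prod_{b=1}^\nu\frac{\lambda(\pi_b)}{\lambda(\pi_b')}\ll_\nu M(H\log^2X)^\nu .$$
\end{lem}

Without the resonance condition the sum would typically have size $M^\nu$.

\begin{proof}
Choose $\kappa<1/4$ small in terms of $\nu$. Choose a list as in Lemma~\ref{pigeon} whose first member is large in terms of $\nu$ and $\kappa$, and let $r$ exceed its last member.

\emph{Division into steps.} Consider the quotients $\lambda_{i+1}/\lambda_i$ met in passing from the $\pi_b$ to the $\pi'_b$. Omit the last one for each $b$. By Lemma~\ref{words}, the positive parts of the logarithms of the others have sum $O(\nu\log M)$. So for some $\Lambda$ in the list, only
\begin{equation}\label{few}
O(\nu+\nu\kappa\log M/\log\Lambda)
\end{equation}
of the quotients exceed $D\coloneqq\Lambda^\kappa$. We fix $\Lambda$ and consider the tuples with this property.

Let $J$ be maximal with $\Lambda^{2J}\le\max(1,M^2/H)$. For $0\le j\le J$ put $L_{b,j}=\Lambda^jL_b$, and let $\pi_{b,j}$ be the $L_{b,j}$-stopped initial part of $\pi_b'$. For $j<J$, the \emph{step} $(b,j)$ leads from $\pi_{b,j}$ to $\pi_{b,j+1}$ and has weight $\lambda(\pi_{b,j})/\lambda(\pi_{b,j+1})$. We call it
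\begin{itemize}
\item \emph{idle} if $\pi_{b,j+1}=\pi_{b,j}$;
\item \emph{calm} if it is not idle, $\lambda(\pi_{b,j})\le DL_{b,j}$, and every quotient met in the step is at most $D$;
\item \emph{rough} otherwise.
\end{itemize}
Fix the types of all steps, in at most $3^{\nu J}$ ways.

\emph{Rough steps.} If $(b,j)$ is rough and $\pi_{b,j}\neq\pi_b$, then a quotient greater than $D$ occurs in this step or at the end of $\pi_{b,j}$. So \eqref{few} also bounds the number of rough steps. If $(b,j')$ is the next step that is not idle, then $L_{b,j'}\le\lambda(\pi_{b,j+1})<\Lambda L_{b,j'}$. By \eqref{weight} and the remark following it, the total weight of the choices in a rough step is $O(\Lambda^3)$. An extra factor $\log X$ is needed at most once for each $b$, when there is no such $j'$.

\emph{Calm steps.} Fix $j$, and let $A$ be the set of $b$ for which $(b,j)$ is calm. Fix all the $\pi_{b,j}$, and fix $\pi_{b,j+1}$ for $b\notin A$. We claim that
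\begin{equation}\label{claim}
\text{the possible tuples $(\pi_{b,j+1})_{b\in A}$ have total weight at most $D^{O(\nu)}$.}
\end{equation}

For each such tuple choose $q_b,c_b$ as in the definition of resonance. Apply Lemma~\ref{velocity} to $\pi_{b,j}$ for $b\in A$, and to $\pi_{b,j+1}$ for $b\notin A$. The fans beyond $\pi_{b,j+1}$ contribute $O(\Lambda^{-2j-2})$ to $c_b\nabla z(q_b)$. Put
$$u=\Lambda^{2j+2}\sum_{b\in A}c_b\sum_iU_{b,i},$$
where $i$ runs over the fans added in step $(b,j)$. Then $|u-v|\ll\nu$ for some $v$ in the span of $V$ and the coefficients of the polynomials $Q$. This space is fixed, and its dimension is at most $4\nu$.

Let $\Sigma_b$ be the path formed by the added fans and the next triangle. It starts at a fixed triangle $\Delta_b$ and has length $O(D\log\Lambda)$. The vector $u$ is supported on the orbits of the sides of the triangles in the $\Sigma_b$.

Among the finitely many vectors $v$ obtained in this way, choose a basis of their span with maximal volume. By Cramer's rule, every $v$ is a combination of this basis with coefficients in $[-1,1]$. Let $E_0\subset E$ be the union of the supports of the vectors $u$ corresponding to the basis. Then $|E_0|\ll\nu^2D\log\Lambda$, and for every tuple
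\begin{equation}\label{small}
u_{\mathfrak e}\ll\nu^2\qquad(\mathfrak e\notin E_0).
\end{equation}

For $b\in A$, let $p_{i+1}$ be the first vertex of $\pi_{b,j+1}$ with $\lambda_{i+1}\ge L_{b,j+1}/D^2$. Since the step is calm and $D^4<\Lambda$, we have $\lambda_{i+1}\le L_{b,j+1}/D$, and the fans at $p_{i-1}$ and $p_i$ are both among those added. Let $f_b$ be the side opposite to $p_i$ in the last triangle of the fan at $p_i$. By Lemma~\ref{velocity}(2), it contributes an amount of size $\gg D^2$ to $u$. By \eqref{small}, one of the following must hold:
\begin{enumerate}
\item[(i)] the orbit of $f_b$ belongs to $E_0$;
\item[(ii)] $f_b$ is $G$-equivalent to a different side of a triangle in $\Sigma_b$;
\item[(iii)] $f_b$ is $G$-equivalent to a side of a triangle in $\Sigma_{b'}$, for some $b'\in A$ with $b'\ne b$.
\end{enumerate}

We now use the hypothesis on $G$. The elements moving $\Delta_b$ by at most $r$ lie in a cyclic group. Hence an orbit contains only $O(D\log\Lambda)$ of the edges that can occur as $f_b$. Moreover, the nontrivial elements of this cyclic group have a common axis or fixed point $\mathcal A_b$ in the tree. In case (ii), the segment joining the midpoints of the two equivalent sides meets $\mathcal A_b$. The earlier of the two sides is therefore within distance $2$ of the convex hull of $\Delta_b$ and $\mathcal A_b$. This leaves a fixed set of $O(D\log\Lambda)$ orbits. We add these to $E_0$, so that only (i) and (iii) remain, and $|E_0|\le D^2$.

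Given $f_b$, there are $O(1)$ choices for the word up to $p_{i+1}$, and then $O(D^6)$ choices for $\pi_{b,j+1}$, by Lemma~\ref{words}(3). So there are at most $D^{11}$ choices for $\pi_{b,j+1}$ in case (i). The same is true in case (iii) once $\pi_{b',j+1}$ is known. Without either condition there are $O(D^2\Lambda^2)$ choices.

Draw one arrow $b\to b'$ for each $b$ that is not in case (i). There are at most $\nu^\nu$ such diagrams. The cycles of a diagram are disjoint and have length at least two, so there are at most $|A|/2$ of them. Choose one word in each cycle freely, and choose all other words by following the arrows backwards from these and from the words in case (i). This gives at most $\Lambda^{|A|}D^{O(\nu)}$ tuples. Each has weight at most $(D/\Lambda)^{|A|}$, which proves \eqref{claim}.

\emph{Conclusion.} By \eqref{weight}, the passage from $\pi_{b,J}$ to $\pi_b'$ has total weight $O(\Lambda^2H\log X)$. Since $\Lambda^J\le M$, the product of all our bounds is $\ll_\Lambda M^{O(\nu\kappa)}(H\log^2X)^\nu$. The constant in the exponent is absolute, so the lemma follows for small $\kappa$.
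\end{proof}

\section{The gradients of the moduli}\label{energy}

From now on $\delta>0$ is small, $\ell=\lceil3\delta^{-2}\rceil$, and $G$ is $r$-tangle-free with $r$ large in terms of $\delta$. Implied constants may depend on $G$ and $\delta$, \emph{except that those occurring in exponents are absolute}. In this section $\tau\in\cQ$ is fixed.

\subsection{A bound for block matrices}
Let $A=(A_{uv})$ be a Hermitian block matrix on $\bigoplus_u\mathcal H_u$, supported on the edges of a finite graph without loops. Let $\beta$ be the largest norm of a block column. The non-backtracking operator acts on families $g_{uv}\in\mathcal H_v$, indexed by directed edges, by $(\mathsf Ng)_{uv}=\sum_{w\ne u}A_{vw}g_{vw}$. Let $\rho$ be its spectral radius.

\begin{lem}\label{IB} We have $\|A\|\le3\max(\beta,\rho)$.
\end{lem}
\begin{proof}
Let $y$ be real with $|y|<1/(2\max(\beta,\rho))$. Put $C_{uv}=(1-y^2A_{uv}A_{vu})^{-1}$, and define a Hermitian operator by
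$$(\mathsf M_yf)_u=f_u-y\sum_vC_{uv}A_{uv}f_v+y^2\sum_vC_{uv}A_{uv}A_{vu}f_u .$$
Suppose that $\mathsf M_yf=0$ with $f\neq0$, and put $g_{uv}=C_{vu}(f_v-yA_{vu}f_u)$. Then $g_{uv}+yA_{vu}g_{vu}=f_v$ and $y\sum_wA_{vw}g_{vw}=f_v$. Thus $g\ne0$ and $y\mathsf Ng=g$, which is impossible. Since $\mathsf M_0=1$, continuity shows that $\mathsf M_y$ is positive. On the other hand,
$$|\langle(\mathsf M_y-1+yA)f,f\rangle|\le2y^2\sum_{u,v}\|A_{vu}f_u\|^2\le\tfrac12\|f\|^2.$$
Hence $yA\le3/2$ for both signs of $y$.
\end{proof}

\subsection{The interaction of two adjacent blocks}
Let $X^{c(\delta)}\le R\le X^{1/2}$, where $c(\delta)>0$, and put $U=R^{2-\delta}$. Fix a word $(p_{-1},p_0,p_1)$ with digit at most $R^\delta$. Let $\mathcal X$ and $\mathcal Y$ be sets of words starting at $p_0$ which continue it backwards through $p_{-1}$ and forwards through $p_1$, respectively. Assume that all their digits are at most $R^\delta$ and that $R\le\lambda(\pi)\ll R^{1+\delta}$. We denote these words by the coordinates $x,y$ of their endpoints. Each set lies in an interval of bounded length, and $1\ll|x-y|\ll R^\delta$.

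\begin{prop}\label{matrix} Let $K(\xi)=\big(e(\xi\cdot\nabla\log|x-y|)\big)_{x\in\mathcal X,\,y\in\mathcal Y}$. If $q\ge1$ is bounded in terms of $\delta$, the mean of $\|K(\xi)\|^q$ over $|\xi|\le U$ is $\ll R^{(1+O(\delta))q}$.
\end{prop}
\begin{proof}
Put $P=\lceil R^\delta\rceil$. For $P$-adic intervals $I,J$ of length at most $1$, let $K_{IJ}$ be the corresponding submatrix. Divide $I$ and $J$ into $P$ equal parts, and separate the even-numbered parts from the odd-numbered ones. Apply Lemma~\ref{IB} to $\left(\begin{smallmatrix}0&K'\\K'^*&0\end{smallmatrix}\right)$ for each of the four resulting submatrices $K'$. This gives
$$\|K_{IJ}\|\le12\max\big(\|K_{I'J}\|,\|K_{IJ'}\|,\rho_{IJ}\big),$$
where $I',J'$ run over the parts and $\rho_{IJ}$ is the largest of the four spectral radii.

We iterate until $U|I||J|<4$. This takes $O(1/\delta)$ steps and involves $R^{O(1)}$ pairs of intervals. Each interval $I$ that occurs contains $O(|I|R^{2+2\delta})$ points. So the Hilbert--Schmidt norm of a terminal submatrix is $\ll R^{1+O(\delta)}$. It therefore suffices to show that, for an odd $d\ge\max(q,1/\delta)$ and $M^2\coloneqq U|I||J|\ge4$, the mean of $\rho_{IJ}^{2d}$ is $\ll R^{2d+O(\delta d)}$.

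Use $\rho^{2d}\le\|\mathsf N^d\|_{\rm HS}^2$, and integrate against a nonnegative majorant of $|\xi|\le U$ whose Fourier transform is supported in $|\cdot|\le1/U$. The mean is then $O(P)$ times the number of cyclic sequences $x_0,\dots,x_{2d-1}$, alternately in $I$ and $J$, with the following properties. The points $x_{i-1}$ and $x_{i+1}$ lie in non-adjacent parts for $i\ne0,d$, and
$$\Big|\sum_i(-1)^i\nabla\log|x_i-x_{i+1}|\Big|\le\frac1U.$$
After division by $|I||J|$, the last condition reads $|\sum_ic_i\nabla x_i|\le M^{-2}$, where
$$|c_i|=\frac{|x_{i+1}-x_{i-1}|}{|I||J|\,|x_i-x_{i+1}||x_i-x_{i-1}|}.$$

Fix $x_0$ and $x_d$, in $R^{O(1)}$ ways, and let $V$ be the span of their gradients. For the other $i$, fix a dyadic range $L_i^2\le|c_i|\le2L_i^2$. If $x_i\in I$, then $R^{-O(\delta)}\ll L_i^2|I|\ll1$, and similarly for $J$. In particular $ML_i\le R$. Since the digits are at most $R^\delta$, there are $R^{O(\delta)}$ choices for the $L_i$-stopped initial part of $x_i$. We fix these as well.

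The $ML_i$-stopped initial parts form a resonant tuple, with $\nu=2d-2$ and $H=1$. Each has weight $\gg R^{-O(\delta)}/M$. By Lemma~\ref{key} there are $\ll M^{2d-1}R^{O(\delta d)}$ such tuples. By Lemma~\ref{words}(3), each initial part has $\ll R^{2+O(\delta)}|I|/M^2$ completions if $x_i\in I$, and similarly for $J$. The total count is
$$\ll R^{O(1+\delta d)}\big(R^4|I||J|/M^2\big)^{d-1}\ll R^{2d+O(\delta d)}.\qedhere$$
\end{proof}

\subsection{Additive energy}
For a finite family $(v_\pi)$ in $\R^E$, let $\mathcal E(U)$ be the number of $2\ell$-tuples with
$$|v_{\pi_1}+\dots+v_{\pi_\ell}-v_{\pi_{\ell+1}}-\dots-v_{\pi_{2\ell}}|\le1/U.$$
We use two standard facts. First, $\mathcal E(U)\asymp\mathcal E(2U)$. Second, $\mathcal E(U)$ is comparable to the mean of $|\sum_\pi e(\xi\cdot v_\pi)|^{2\ell}$ over $|\xi|\le U$. Thus $\mathcal E^{1/2\ell}$ satisfies the triangle inequality up to a constant independent of the number of summands.

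\begin{prop}\label{chain} Let $\mathcal A$ be a set of words which all begin with the same word $(p_0,\dots,p_{i+1})$, $i\ge1$. Suppose that they all end with the same nonempty string of digits $a_{i'},\dots,a_{k-1}$, where $i'>i$ may vary, and that $\lambda(p_i,p_{i'})\le Y$. Then the vectors $v_\pi=\nabla\log\lambda(\pi)$ satisfy $\mathcal E(X^{\delta/2})^{1/2\ell}\ll X^{O(\delta)}Y$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{pigeon} to the digits, with $\kappa=\delta$ and a list ending in $X^{\delta/4}$. After splitting $\mathcal A$, we may fix $R$ in the list so that each word has $O(\delta\log X/\log R)$ digits exceeding $R^\delta$. It is enough to bound $\mathcal E(U)$, where $U=R^{2-\delta}$.

Cut the middle part of a word at vertices $u_0=p_i,u_1,\dots,u_l=p_{i'}$. Here $u_j$ is the first vertex after $u_{j-1}$ with $\lambda(u_{j-1},u_j)\ge R$, or $p_{i'}$ if that comes earlier. Then $l\ll\log X/\log R$. With $u_{-1}=p_0$ and $u_{l+1}=p_k$, repeated use of \eqref{dist} gives
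$$\lambda(\pi)=\prod_{j=-1}^l\lambda(u_j,u_{j+1})\prod_{j=0}^l|z_{u_j}(u_{j-1})-z_{u_j}(p_k)|.$$
For $j\le l-2$ replace $p_k$ by $u_{j+1}$. By Lemma~\ref{words}(1) and (4), this changes $v_\pi$ by $O(R^{-2}\log X)$. That is less than $1/U$, so $\mathcal E(U)$ changes by a bounded factor.

Sort the words into classes by fixing the following data: the number $l$; the $G$-orbits of the three-term subwords centred at $u_1,\dots,u_{l-1}$; the dyadic sizes $R_j$ of $\lambda(u_{j-1},u_j)$; and the set of blocks containing a digit greater than $R^\delta$. The product of the digits at $u_1,\dots,u_{l-1}$ is $\ll Y/\prod R_j$. So for given $R_j$ there are $\ll X^\delta Y/\prod R_j$ classes.

In a class, the $j$-th block ranges over a set $\mathcal B_j$ of strings of digits, and $|\mathcal B_j|\ll R^2R_j$ by Lemma~\ref{words}(3). The modified $v_\pi$ is a sum of terms depending on one block and terms depending on two adjacent blocks. Enlarging the class to $\prod\mathcal B_j$ can only increase $\mathcal E(U)$. For the enlarged class,
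$$\Big|\sum_\pi e(\xi\cdot v_\pi)\Big|\le|\mathcal B_1|^{1/2}|\mathcal B_l|^{1/2}\prod_{j=1}^{l-1}\|K_j(\xi)\|,$$
where the $\mathcal B_j\times\mathcal B_{j+1}$ matrix $K_j$ comes from the factor at $u_j$.

We always have $\|K_j\|\ll R^2(R_jR_{j+1})^{1/2}$. Suppose that $j\le l-2$ and that no digit strictly between $u_{j-1}$ and $u_{j+1}$ exceeds $R^\delta$. Then Proposition~\ref{matrix} replaces $R^2$ by $R^{O(\delta)}$ in $L^{2\ell l}$-mean. This applies to all but $O(1+\delta\log X/\log R)$ values of $j$. By H\"older's inequality, each class has $\mathcal E(U)^{1/2\ell}\ll X^{O(\delta)}\prod R_j$. Summing over the classes completes the proof.
\end{proof}

\section{Square-root cancellation in smoothed sums}\label{moments}

Here $\|\cdot\|$ is the $L^{2\ell}$-norm for normalized Lebesgue measure on the cube under consideration, which is $\cQ$ unless stated otherwise.

\subsection{Decoupling the two ends of a word}

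\begin{lem}\label{freeze} Let $\beta>0$. Let $f_i(y)=e(\xi_i\cdot y)g_i(y)$ be at most $X^5$ functions on $[0,1]^E$, with $\partial_y^\alpha g_i\ll_\alpha X^{5-\beta|\alpha|}$. Then
$$\Big\|\sum_if_i\Big\|^{2\ell}\ll\sum\ \prod_{b=1}^{2\ell}\big(\|f_{i_b}\|+X^{-10}\big),$$
where the sum is over the tuples with $|\xi_{i_1}+\dots+\xi_{i_\ell}-\xi_{i_{\ell+1}}-\dots-\xi_{i_{2\ell}}|\le1$.
\end{lem}
\begin{proof}
Up to $O(X^{-20})$, each $g_i$ is a Taylor polynomial of degree $O(1/\beta)$. By equivalence of norms, its coefficients are $\ll\|f_i\|+X^{-10}$. Treat each monomial separately and bound it by $1$. Then expand the $2\ell$-th power of the remaining sum, and integrate against a nonnegative majorant of the cube whose Fourier transform is supported in $[-1,1]^E$.
\end{proof}

Let $|m|,|n|\le X$, with either $mn\ne0$ or $m=n=0$, and let $1\le B\le X$. For $i=1,2$, let $\mathcal P_i$ be a set of words with $p_0=\infty$, with $p_1$ in a fixed finite set, and with $Y_i\le\lambda(\pi)<2Y_i$. Assume that
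$$Y_1^2\ll1+|n|/B,\qquad Y_2^2\ll1+|m|/B.$$
For each $\pi$ in either set, let $q_\pi$ be the endpoint of some extension of $\pi$.

\begin{prop}\label{decouple} If $\partial^\alpha g_{\pi\pi'}\ll_\alpha X^3(BX^{6\delta})^{|\alpha|}$ on $\cQ$, then
$$\Big\|\sum_{\pi\in\mathcal P_1}\sum_{\pi'\in\mathcal P_2}e\big(n\zeta(q_\pi)-m\zeta(q_{\pi'})\big)g_{\pi\pi'}\Big\|\ll X^{O(\delta)}Y_1Y_2\big(1+\max\|g_{\pi\pi'}\|\big).$$
\end{prop}
\begin{proof}
The case $m=n=0$ is trivial. Otherwise put
$$M=X^\delta,\qquad B_j=X^2M^{-2j},\qquad L_{1,j}^2=|n|/B_j,\qquad L_{2,j}^2=|m|/B_j.$$
Let $J\le1/\delta$ be the last index with $B_J\ge BX^{6\delta}$.

At stage $j$ we partition $\mathcal P_i$ as follows. If $L_{i,j}\le Y_i$, we group the words by their $L_{i,j}$-stopped initial part $\tilde\pi$, and give the group the weight $1/\lambda(\tilde\pi)$. Otherwise we use singletons, with weight $1/Y_i$. A \emph{cell} $C$ is a product of a part of $\mathcal P_1$ and a part of $\mathcal P_2$. Let $w_C$ be the product of their weights and $F_C$ the corresponding subsum. Put $\mathcal N_j=\max\|F_C\|/w_C$, over the cells of stage $j$.

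At stage $0$ there are $O(1)$ cells, each of weight $\asymp1$. At stage $J$ a cell has $X^{O(\delta)}$ elements, by Lemma~\ref{words}(3). Thus $\mathcal N_J\ll X^{O(\delta)}Y_1Y_2\max\|g_{\pi\pi'}\|$. There are at most two values of $j$ for which $L_{i,j}\le Y_i<L_{i,j+1}$ for some $i$. For these, the triangle inequality, \eqref{weight} and Lemma~\ref{words}(3) give $\mathcal N_j\ll X^{O(\delta)}\mathcal N_{j+1}$. It remains to show that for all other $j<J$,
\begin{equation}\label{step}
\mathcal N_j\ll X^{O(\delta^2)}(\mathcal N_{j+1}+1).
\end{equation}

Suppose that $L_{i,j+1}\le Y_i$ for both $i$. If instead one partition already consists of singletons, its phase is a common unimodular factor and is simply omitted below. Let $C$ be a cell of stage $j$, whose initial parts end at $p,p'$. Let $C'\subset C$ be a cell of stage $j+1$, whose initial parts end at $q,q'$. By \eqref{dist} and Lemma~\ref{words}, for $\pi$ occurring in $C'$,
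\begin{align*}
n\,\partial^\alpha(\zeta(q)-\zeta(p))&\ll B_j(\log X)^{|\alpha|},\\
n\,\partial^\alpha(\zeta(q_\pi)-\zeta(q))&\ll B_{j+1}(\log X)^{|\alpha|},
\end{align*}
and similarly for $m$.

Tile $\cQ$ by cubes $\tau_1+\sigma[0,1]^E$ with $\sigma\asymp X^{-\delta^2}/B_{j+1}$. Note that $B_j\le B_{j+1}^2$. On each cube, Lemma~\ref{freeze} therefore applies with $\beta=\delta^2/2$ to the functions $e(-n\zeta(p)+m\zeta(p'))F_{C'}$. Up to a common translation, their frequencies are $\sigma\nabla(n\zeta(q)-m\zeta(q'))(\tau_1)$. Multiply the condition in that lemma by $h/(\sigma B_j)$. It then implies that the $4\ell$ initial parts form a resonant tuple, with coefficients $\pm L_{i,j}^2$, with $V=\R\nabla h$, and with $H\ll X^{\delta^2}$. By Lemma~\ref{key}, on the small cube,
$$\Big(\frac{\|F_C\|}{w_C}\Big)^{2\ell}\ll M\big(X^{\delta^2}\log^2X\big)^{4\ell}\sum_{C'\subset C}\Big(\frac{\|F_{C'}\|}{w_{C'}}+1\Big)^{2\ell}.$$
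Average over the small cubes. Since there are $O(X^2)$ cells $C'$ and $\ell\ge\delta^{-2}$, we obtain \eqref{step}.
\end{proof}

\subsection{The moment estimate}
For a weight $\omega$ on the double cosets that does not depend on $\tau$, put
$$\cD_\omega(m,n;x,t)=\sum_cS_\omega(m,n;c)\,W(c/x)\,c^{it}.$$
This sum involves $O(x^2)$ double cosets.

\begin{thm}\label{moment} Let $|\omega|\le1$, $1\le x\le X$ and $|m|,|n|,|t|\le X$.
\begin{enumerate}
\item If $mn\ne0$, then $\|\cD_\omega\|\ll X^{O(\delta)}x(1+x/\mu)$.
\item If $|t|\ge X^{5\delta}$, and $mn\neq0$ or $m=n=0$, then $\|\cD_\omega\|\ll X^{O(\delta)}x$.
\end{enumerate}
\end{thm}
\begin{proof}
Put $L_1^2=\max(1,|n|/B)$ and $L_2^2=\max(1,|m|/B)$, where $B$ is the least number $\ge\max(1,|t|X^{-5\delta})$ for which $L_1L_2\le x$.

For each double coset that contributes somewhere on $\cQ$, choose a word $(p_0,\dots,p_k)$ from $\infty$ to $\g\infty$. By \eqref{entries}, $\lambda_k\asymp x$. Choose $\g$ in its double coset so that $p_1$ and $\g^{-1}p_{k-1}$ lie in a fixed finite set. We may discard the $O(1)$ cosets with $k=1$.

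Let $i\in[1,k-1]$ be least with $\lambda_{i+1}\ge L_1$, or $i=k-1$ if there is no such index. Let $i'\in[i,k-1]$ be greatest with $\lambda(p_{i'-1},p_k)\ge L_2$, or $i'=i$ if there is none. Since $L_1L_2\le x$, Lemma~\ref{words}(1) gives in all cases
\begin{equation}\label{cuts}
\lambda_i\ll L_1\ll\lambda_{i+1},\qquad\lambda(p_{i'},p_k)\ll L_2\ll\lambda(p_{i'-1},p_k).
\end{equation}
Sort the cosets by the dyadic sizes $Y_1$ of $\lambda_i$ and $Y_2$ of $\lambda(p_{i'},p_k)$, by the digits $a=a_i$ and $a'=a_{i'}$, and by whether $i=i'$.

In each class put $\pi=(p_0,\dots,p_i)$ and $\pi'=\g^{-1}(p_k,\dots,p_{i'})$. These words determine $q_\pi=p_{i+1}$ and $q_{\pi'}=\g^{-1}p_{i'-1}$. The sum over the class has the form of Proposition~\ref{decouple}, with
\begin{multline*}
g_{\pi\pi'}=\sum_\g\omega(\g)W(c_\g/x)c_\g^{it}\\
\times e\big(n(\zeta(\g\infty)-\zeta(q_\pi))-m(\zeta(\g^{-1}\infty)-\zeta(q_{\pi'}))\big).
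\end{multline*}
By \eqref{cuts}, the last phase has derivatives $O(B(\log X)^{|\alpha|})$. So the hypothesis of that proposition holds.

If $i=i'$, then $g_{\pi\pi'}$ has at most one term and $Y_1Y_2\asymp x/a$. These classes contribute $\ll X^{O(\delta)}x$ in total. If $i<i'$, then
$$\lambda(p_i,p_{i'})\asymp Y\coloneqq\frac x{aa'Y_1Y_2},\qquad1\ll Y\ll\frac x{L_1L_2},$$
and $g_{\pi\pi'}$ has $O(Y^2)$ terms. The sum of $Y_1Y_2Y$ over these classes is $\ll x\log^4X$. If $|t|<X^{5\delta}$, then $L_1L_2=\min(x,\mu)$. Hence $g_{\pi\pi'}\ll Y(1+x/\mu)$, which proves (1) in this case.

For $|t|\ge X^{5\delta}$ it suffices to show that $\|g_{\pi\pi'}\|\ll X^{O(\delta)}Y$. This is clear if $L_1L_2=x$. Otherwise $B=|t|X^{-5\delta}$, and we tile $\cQ$ by cubes of side $\sigma\asymp X^\delta/|t|$. On each, Lemma~\ref{freeze} applies with $\beta=\delta$ to the individual terms of $h^{-it}g_{\pi\pi'}$. Their frequencies are $(\sigma t/2\pi)\nabla\log\lambda(\infty,\g\infty)$. Proposition~\ref{chain} now gives the required bound.
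\end{proof}

Fix a basis of the cuspidal homomorphisms of $G$. A weight is \emph{admissible} if it is a basis element $\omega$, or $e^{iu\omega}$ with $-1\le u\le1$, or the constant $1$.

\begin{cor}\label{ae} For $\tau\in\Omega$ outside a set of Hausdorff codimension at least $1/\delta$, the bounds of Theorem~\ref{moment} hold for $|\cD_\omega(m,n;x,t)|$ itself. They hold for all admissible weights and all dyadic $x$ and $X\ge2$, with constants depending on $\tau$.
\end{cor}
\begin{proof}
Admissible weights are $O(\log X)$ on the cosets concerned. Rounding $t$ and $u$ to $X^{-2}\Z$ changes $\cD_\omega/x$ by $O(1)$, and leaves $O(X^8)$ sums to consider. The same is true of a change of $\tau$ by $X^{-3}$. Apply Markov's inequality on each cube $\cQ$. The set where one of the sums exceeds its bound by a factor $X^\delta$ is then covered by $O(X^{3|E|+8-2\ell\delta})$ cubes of side $X^{-3}$. The points lying in this set for infinitely many dyadic $X$ form a set of codimension at least $(2\ell\delta-8)/3\ge1/\delta$.
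\end{proof}

By Mellin inversion we may multiply $W(c/x)$ in the corollary by any function of $c/x$ with bounded derivatives, provided that in part (2) we take $2X^{5\delta}\le|t|\le X/2$.

\section{The Kloosterman zeta functions}\label{zeta}

Fix $\tau$ as in Corollary~\ref{ae}, and put $\G=G_\tau$. Let $mn\ne0$, and write $s=\sigma+it$. By linearity we may replace $S^*$ by $S_\omega$, where $\omega$ is a basis element.

\subsection{Reduction to the Selberg range}

\begin{lem}\label{kernel} Suppose that $|k(T)|+\frac T{1+T}|k'(T)|\le\min(T^{5/2},T^{1/2})$ for $T>0$. Then, for every admissible weight $\omega'$,
$$\sum_cS_{\omega'}(m,n;c)k(\mu/c)\ll\mu^{1+O(\delta)}.$$
\end{lem}
\begin{proof}
Corollary~\ref{ae} gives $\cD_{\omega'}\ll(x\mu(1+|t|))^\eta x(1+x/\mu)$, with $\eta=O(\delta)$. Insert $W(c/x)$ and put $T=\mu/x$. Let $\tilde k$ be the Mellin transform of $k(\mu/c)$, cut off smoothly outside the support of $W(c/x)$. By Cauchy--Schwarz and Plancherel,
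$$\int|\tilde k(it)|(1+|t|)^\eta\,dt\ll\min(T^{5/2},T^{1/2})(1+T)^{1/2+\eta}.$$
So each $x$ contributes $\ll\mu^{1+2\eta}\min(1,T^{1/2-\eta})$, and we sum over dyadic $x$.
\end{proof}

\begin{prop}\label{continuation} Let $Z$ be $Z_{m,n}$ or $Z^*_{m,n}$. Then $Z$ has the continuation stated in Theorem~\ref{A}. For fixed $\sigma_0>1/2$, for $\sigma_0\le\sigma\le2$, and for $s$ bounded away from the $s_j$,
$$Z(s)\ll\mu^{O(\delta)}|s|^{O(1)}.$$
The coefficients of the principal parts of $\mu^{2s-1}Z(s)$ are $\ll\mu^{O(\delta)}$.
\end{prop}
\begin{proof}
Let $F$ be as in Section~\ref{notation}, and let $\psi_n(z,s)=(|n|y)^se^{-2\pi|n|y}e(nx)$ for $z=x+iy$. For $\sigma>1$ and real $u$, define the $\G$-invariant functions
$$P_{n,u}(s)=\sum_{\g\in\G_\infty\backslash\G}(e^{iuF}\psi_n)(\g z,s),\qquad\dot P_n(s)=\sum_{\g\in\G_\infty\backslash\G}(F\psi_n)(\g z,s).$$
Write $P_n=P_{n,0}$. Norms and inner products are now taken in $L^2(\G\backslash\mathbb H)$. For $\Re w>1$, unfolding gives
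\begin{equation}\label{unfold}
\langle P_{n,u}(s),P_{m,u}(\bar w)\rangle=\mathbf 1_{m=n}\frac{|n|\,\G(s+w-1)}{(4\pi)^{s+w-1}}+\sum_cS_{e^{iu\omega}}(m,n;c)\,k_{s,w}\Big(\frac\mu c\Big).
\end{equation}
In polar coordinates, with $\pm$ the sign of $mn$,
$$k_{s,w}(T)=T^{s+w}\int_{-\pi/2}^{\pi/2}(\cos\phi)^{s+w-2}\int_0^\infty v^{w-s}e^{-2\pi T(ve^{i\phi}+v^{-1}e^{\pm i\phi})}\frac{dv}v\,d\phi.$$
The inner integral equals $2K_{w-s}(4\pi Te^{i\phi})$ if $mn>0$, and $2e^{-i\phi(w-s)}K_{w-s}(4\pi T)$ if $mn<0$. Differentiating \eqref{unfold} at $u=0$ gives
\begin{equation}\label{unfold2}
\langle\dot P_n(s),P_m(\bar w)\rangle-\langle P_n(s),\dot P_m(\bar w)\rangle=\sum_cS_\omega(m,n;c)\,k_{s,w}(\mu/c).
\end{equation}

\emph{Norms for $3/2\le\sigma\le4$.} For $\Re z>0$ and $a=\Re\nu\in\{0,\pm1\}$, we have
$$K_\nu(z)=\frac12\int_\R e^{-z\cosh v+\nu v}\,dv\ll|z|^{-1/2}(\Re z)^{-|a|}e^{-\Re z/2},$$
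uniformly in $\Im\nu$. If $\Re z\ge|\Im z|$, this follows by taking absolute values. Otherwise it follows from the second derivative test, since the modulus of the integrand is unimodal. Take $m=n$ and $w=\bar s$, and use $K_\nu'=-(K_{\nu-1}+K_{\nu+1})/2$. We obtain
$$k_{s,\bar s}(T)\ll\min(T^{2\sigma-1/2},T^{1/2}),\qquad Tk'_{s,\bar s}(T)\ll\min(T^{2\sigma-1/2},T^{3/2}).$$
By \eqref{unfold} and Lemma~\ref{kernel}, $\|P_{n,u}(s)\|\ll|n|^{1/2+O(\delta)}$ for $|u|\le1$.

Let $A=\lceil4/\delta\rceil$ and $u_0=|n|^{-\delta}/A$. There are constants $\beta_l$ such that $y=\sum_{l=0}^A\beta_le^{ily}+O(|y|^{A+1})$ for real $y$. We take $y=u_0F$. The Poincar\'e series of $|F|^{A+1}|\psi_n|$ is $O(|n|^4)$, so
$$\dot P_n(s)=u_0^{-1}\sum_l\beta_lP_{n,lu_0}(s)+O(1).$$
Hence $\|\dot P_n(s)\|\ll|n|^{1/2+O(\delta)}$ as well.

\emph{Continuation of the Poincar\'e series.} Let $\mathcal R(s)=(\Delta-s(1-s))^{-1}$, and let $\perp$ denote projection onto the orthogonal complement of the constants. We have $(\Delta-s(1-s))\psi_n(s)=4\pi s\psi_n(s+1)$ and $P_n=P_n^\perp$. Therefore
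$$P_n(s)=4\pi s\mathcal R(s)P_n(s+1),\qquad\dot P_n^\perp(s)=\mathcal R(s)\big(4\pi s\dot P_n(s+1)+[\Delta,F]P_n(s)\big)^\perp.$$
The commutator $[\Delta,F]$ is a first order operator with compact support on $\G\backslash\mathbb H$. Thus $\|[\Delta,F]P\|\ll\|P\|+\|\Delta P\|$. On the complement of the constants, $\mathcal R(s)$ is holomorphic for $\sigma>1/2$ apart from simple poles at the $s_j$, and it is bounded in the region of the proposition. So $P_n$ and $\dot P_n^\perp$ continue to $\sigma>1/2$, with poles of order at most one and two respectively. In that region their norms are $\ll|s|^{O(1)}|n|^{1/2+O(\delta)}$. Since $P_m=P_m^\perp$, we may replace $\dot P_n$ by $\dot P_n^\perp$ in \eqref{unfold2}.

\emph{Extraction of $Z$.} Take $w=s+2$ and put $\mathcal G(z)=z^2K_2(z)/2$. With $z=4\pi Te^{i\phi}$ or $z=4\pi T$, according to the sign of $mn$,
$$k_{s,s+2}(T)=\frac{T^{2s}}{4\pi^2}\int_{-\pi/2}^{\pi/2}(\cos\phi)^{2s}e^{-2i\phi}\mathcal G(z)\,d\phi.$$
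For $|z|\le1$, both $\mathcal G(z)-1$ and $z\mathcal G'(z)$ are $O(|z|^2)$. For $|z|\ge1$, both $\mathcal G$ and $\mathcal G'$ are $O(|z|^{3/2}e^{-\Re z})$. Replacing $\mathcal G$ by $1$ gives $\varkappa(s)T^{2s}$, where
$$\varkappa(s)=\frac{s\,\G(s+1/2)}{4\pi^{3/2}\,\G(s+2)},\qquad|\varkappa(s)|\asymp|s|^{-1/2}.$$
It follows that $k_{s,s+2}(T)-\varkappa(s)T^{2s}\Theta(T)$ satisfies the hypothesis of Lemma~\ref{kernel}, up to a factor $O(|s|)$. Its sum over $c$ converges absolutely and is holomorphic for $\sigma>1/2$.

By \eqref{unfold} and \eqref{unfold2}, the series $\sum_cS(m,n;c)(\mu/c)^{2s}\Theta(\mu/c)$ and its analogue for $S_\omega$ therefore have the stated continuation, and are $\ll\mu^{1+O(\delta)}|s|^{O(1)}$. Cauchy's formula bounds their principal parts. The remaining part of $Z(s)$ has the weight $1-\Theta(\mu/c)$, so it is a finite sum over $c\le\mu$. By Corollary~\ref{ae} it is $\ll(\mu|s|)^{O(\delta)}$.
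\end{proof}

From now on, $\delta$ is a small absolute constant times $\eps^2$, and $\sigma_0\in(1/2,1/2+\delta)$ is less than every $s_j$. We give the proofs for $S^*$. Those for $S$ are identical.

\subsection{Proof of Theorem \ref{A}}
Part (1) is contained in Proposition~\ref{continuation}. For part (2) we may assume $\sigma\le2$. Take a dyadic $X\asymp(2\mu|t|)^{C/\eps}$, with $C$ a large absolute constant. It is enough to show that $Z^*_{m,n}(s)\ll X^{O(\delta)}$. If $|t|<X^{5\delta}$, this follows from Proposition~\ref{continuation}. Otherwise consider
$$\sum_c\frac{S^*(m,n;c)}{c^{2s}}\Theta(c/X)=\frac1{2\pi i}\int_{(2)}Z^*_{m,n}(s+w/2)X^w\tilde\Theta(w)\,dw,$$
where $\tilde\Theta$ is the Mellin transform. The left side is $\ll X^{O(\delta)}$ by Corollary~\ref{ae}.

Move the contour to $\Re(s+w/2)=\sigma_0$, where $\Re w\le-\eps$. The new integral is $\ll\mu^{O(\delta)}|t|^{O(1)}X^{-\eps}\ll1$. The pole at $w=0$ gives $Z^*_{m,n}(s)$. The other poles have $|\Im w|\ge X^{5\delta}$, so their residues are $O(1)$ by the rapid decay of $\tilde\Theta$. \qed

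\subsection{Proof of Theorem \ref{B}}
Let $X$ be the least dyadic number $\ge8x|mn|$. Put $U=X^{6\delta}$, $A=\lceil1/\delta\rceil$ and
$$\Phi(y)=\frac1{2\pi i}\int_{(2)}e^{-wy-(w/U)^{4A}}\frac{dw}w,\qquad\Psi(y)=\mathbf 1_{y\le0}-\Phi(y).$$
Then
$$\sum_c\frac{S^*(m,n;c)}c\Phi\Big(\log\frac cx\Big)=\frac1{2\pi i}\int_{(2)}Z^*_{m,n}\Big(\frac{1+w}2\Big)x^we^{-(w/U)^{4A}}\frac{dw}w.$$
Move the contour to $\Re w=2\sigma_0-1$. By Proposition~\ref{continuation}, the new integral is $\ll X^{O(\delta)}$. Near the poles $w=2s_j-1$ the exponential factor is $1+O(X^{-24})$. So, up to $O(1)$, the residues are the main terms of the theorem, with $q_j,r_j\ll\mu^{O(\delta)}$ independent of $x$.

It remains to treat $\Psi$. Shifting to $\Re w=\pm U$ shows that $\Psi(y)\ll e^{-U|y|}$. Up to $O(1)$, we may therefore insert a weight $W(c/x')$ and consider only $O(1)$ dyadic values $x'\asymp x$. We have
$$\int\Psi(y)e^{ity}\,dy=\frac{1-e^{-(t/U)^{4A}}}{it}.$$
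Let $\Psi_1$ be the function whose Fourier transform is this one multiplied by $\Theta(4|t|/X)$. In the sum weighted by $\Psi_1$, the frequencies $|t|\le2X^{5\delta}$ contribute $O(1)$ trivially. The others contribute $\ll X^{O(\delta)}$, by Corollary~\ref{ae}.

Finally, $\Psi(y)-\Psi_1(y)\ll(1+X|y|)^{-2}$ for bounded $y$. Majorize the right side by a function with Fourier transform supported in $[-X,X]$, and use $\langle f,\g\rangle\ll\log X$. The contribution of $\Psi-\Psi_1$ is then
$$\ll\frac{\log X}{xX}\int_{-X}^X|\cD_1(0,0;x',t)|\,dt\ll\frac{\log X}{xX}\big(x^2X^{5\delta}+xX^{1+O(\delta)}\big)\ll X^{O(\delta)}.$$
This completes the proof. \qed

\section{Groups with negligible exceptional spectrum}\label{exceptional}

As $\tau\to0$, the surface $G_\tau\backslash\mathbb H$ is bi-Lipschitz to $G\backslash\mathbb H$ with constant tending to $1$. By the min-max principle, the bottom of the nonzero spectrum is therefore continuous at $\tau=0$. For $G=\G_0(N)$ and small $\tau$, the bound of Kim and Sarnak \cite{KS} gives $2s_j-1\le7/32+\eps$ in Theorem~\ref{B}. If $\G_0(N)$ satisfies Selberg's eigenvalue conjecture, the main terms are absorbed in the error term for small $\tau$. Random covers give this last conclusion unconditionally.

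\begin{proof}[Proof of Theorem \ref{C}]
Let $G'$ be the commutator subgroup of $PSL_2(\Z)$. It is free of rank two, and $G'\backslash\mathbb H$ is a once-punctured torus, which has no exceptional eigenvalue \cite{OR}. Choose an action of $G'$ on $k$ points uniformly at random, and let $G$ be a point stabilizer. By \cite[Theorem 1.1]{HM}, with probability tending to $1$ as $k\to\infty$, the action is transitive and $G\backslash\mathbb H$ has no eigenvalue in $(0,1/4-\eps^2/100)$.

Fix $r$. Since $G'$ has finitely many orbits of triangles, there is a finite set $\mathcal S\subset G'$ with the following property: if $G$ is not $r$-tangle-free, then two non-commuting elements of $\mathcal S$ fix a common point. For each such pair the expected number of common fixed points is $O(1/k)$ \cite[Theorem 1.8]{PP}. So for large $k$ there is an $r$-tangle-free $G$ with the above spectral gap. It has positive genus, since it covers a torus.

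Choose $r$ so that Theorem~\ref{B} holds with $\eps/2$ in place of $\eps$. For $\tau$ near $0$ we have $2s_j-1\le\eps/4$ for all $j$. The main terms are then $O((|mn|x)^\eps)$, and \eqref{LS} follows.
\end{proof}

\end{document}
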